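\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\sz}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Almost sure finiteness of Newhouse sinks of bounded cyclicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every smooth surface diffeomorphism has only finitely many sinks that spend a bounded number of iterates outside an isolating neighbourhood of a horseshoe. The horseshoe may have any thickness and any dimension, so the wild hyperbolic sets of Newhouse are included. The same holds for sources and, among area-preserving maps, for elliptic orbits.
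\end{abstract}
\maketitle

\section{Introduction}

Newhouse \cite{N1,N2} found open sets of surface diffeomorphisms in which a Baire generic map has infinitely many sinks. Duarte \cite{Du} found the same phenomenon for elliptic orbits of area-preserving maps. It is expected to be negligible in the sense of measure: see Tedeschini-Lalli and Yorke \cite{TY}, the finiteness conjecture of Palis \cite{P}, and the related conjecture of Carleson \cite{C} on the standard family. For non-invertible surface maps and in higher dimension there are generic families that contradict this expectation \cite{Be,KT}. For surface diffeomorphisms the question is open.

\bigskip

The sinks constructed by Newhouse stay near a thick horseshoe, except for a bounded number of iterates during which they pass through a fold. Probability zero is known when there is a single passage \cite{TY,BD,DS}. Gorodetski and Kaloshin \cite{GK} allow any bounded number of passages, but with one saddle point in place of the horseshoe. This leaves the following problem: near an arbitrary horseshoe, can infinitely many sinks or elliptic orbits with boundedly many passages coexist with positive probability?

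\bigskip

We prove that they cannot (Theorem \ref{main}). The difficulty is that there are exponentially many itineraries, and that an orbit may repeat long parts of its own itinerary. A smooth perturbation cannot tell the repeated parts apart, so the conditions imposed at different passages need not be independent. We show that whatever is lost in independence is recovered in the number of itineraries. This is a statement about the linearized equation, and Yomdin's theory turns it into a bound on probabilities.

\bigskip

Section 2 defines the random perturbation and states the theorem. In Section 3 we code the periodic orbits and reduce the theorem to three assertions. These are proved in Section 4.

\section{Setup and statement of the main result}

\subsection{Horseshoes and cyclicity}
Let $M$ be a closed Riemannian surface. In the \emph{general case}, $\mathcal G$ is the group of $C^\infty$ diffeomorphisms of $M$. In the \emph{conservative case}, it is the subgroup preserving a given area form. We treat both cases together.

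A \emph{horseshoe} of $f\in\mathcal G$ is a nonempty, compact, totally disconnected hyperbolic set $\Lambda$, with one-dimensional stable and unstable bundles, such that $\Lambda=\bigcap_{n\in\mathbb Z}f^n(U)$ for some compact neighbourhood $U$ of $\Lambda$. Such a $U$ is called \emph{isolating}.

\begin{definition}
The \emph{cyclicity} of a periodic orbit relative to $U$ is the number of its points outside $U$. An orbit of period $n$ is a \emph{$\gamma$-saddle} if one of its multipliers has modulus at least $e^{\gamma n}$ and the other has modulus at most $e^{-\gamma n}$.
\end{definition}

If $U$ and $U'$ isolate the same horseshoe, every sufficiently long orbit segment in $U$ has its midpoint in $U'$. Boundedness of the cyclicity therefore does not depend on the choice of $U$.

\subsection{A random perturbation}\label{random}
For each $0<\rho\le1$ fix $O(\rho^{-2})$ bump functions, with $C^r$ norms $O(\rho^{-r})$ and supports of diameter at most $\rho/2$, such that near every point one of them equals $1$. Each bump $\beta$ is supported in a chart of a fixed finite atlas, and we centre the coordinates $(x_1,x_2)$ in its support. Let $\varepsilon_0>0$ be small and put $\delta_n=\varepsilon_0e^{-n^{2/3}}$.

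We define a countable family $(Y_i)$ of vector fields in the general case, and of exact $1$-forms in the conservative case. Its index set is a disjoint union of finite sets $\mathcal I_n$ and $\mathcal J_k$, with $n,k\ge1$.
\begin{itemize}
\item The set $\mathcal I_n$ indexes the fields $\delta_n\beta\,\partial_{x_l}$, or the forms $\delta_n\,d(\beta x_l)$. Here $l=1,2$ and $\beta$ is a bump with $\rho=e^{-\sqrt n}$.
\item The set $\mathcal J_k$ indexes the fields $\varepsilon_0c_k\beta P\,\partial_{x_l}$, or the forms $\varepsilon_0c_k\,d(\beta P)$. Here $\beta$ is a bump with $\rho=1/k$ and $P$ is a monomial of degree at most $2k+2$. We choose $c_k>0$ so that the $C^k$ norms add up to $\varepsilon_02^{-k}$.
\end{itemize}
Then $\sum_i\|Y_i\|_{C^r}\le C_r\varepsilon_0$ for every $r$.

Let $\Omega=[-1,1]^{\mathbb N}$ carry the product $\mathbb P$ of the uniform distributions, and put $Y_a=\sum a_iY_i$ for $a\in\Omega$. In the general case let $g_a(z)=\exp_zY_a(z)$. In the conservative case, identify a neighbourhood of the diagonal in $M\times M$ with a neighbourhood of the zero section of $T^*M$ by Weinstein's theorem \cite{W}. Then let $g_a$ be the map whose graph corresponds to the graph of $Y_a$. In both cases $g_a\in\mathcal G$, and $g_a$ is as close to the identity as we wish if $\varepsilon_0$ is small.

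Differentiating the definition gives
$$X_i(z):=(\partial_{a_i}g_a)(g_a^{-1}z)=B_a(z)\,Y_i(\chi_a z).$$
Here $\chi_a$ is a diffeomorphism $C^1$ close to the identity, and $B_a(z)$ is a linear isomorphism, uniformly bounded together with its inverse. Hence the following hold for every $a\in\Omega$, $z\in M$ and $v\in T_z^*M$.
\begin{itemize}
\item[(P1)] There is $i\in\mathcal I_n$ such that $X_i$ is supported within distance $e^{-\sqrt n}$ of $z$, $\sup|X_i|\le C\delta_n$, and $|v(X_i(z))|\ge\delta_n|v|/C$.
\item[(P2)] Given at most $k$ points $z_l$, there is a combination $X$ of the $X_i$, $i\in\mathcal J_k$, with coefficients at most $C_k$ in modulus, which is supported within distance $1/k$ of $z$, vanishes at the $z_l$, and satisfies $|v(X(z))|\ge|v|\prod_l\dist(z,z_l)^2$.
\end{itemize}
For (P2), use the polynomial $\prod_l|x-\chi_az_l|^2$, taken over the points in the support of the bump. Multiply it by a constant vector in the general case, and by an affine function vanishing at $\chi_az$ in the conservative case.

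\subsection{Statement of the main result}

\begin{theorem}\label{main}
Let $f_0\in\mathcal G$ be arbitrary. For $\mathbb P$-almost every $a$, the map $f_a=g_a\circ f_0$ has the following properties. For every horseshoe of $f_a$, every isolating neighbourhood $U$ and every $L\in\mathbb N$:
\begin{enumerate}
\item there is $\gamma>0$ such that every periodic orbit of cyclicity at most $L$ and of sufficiently large period is a $\gamma$-saddle;
\item only finitely many periodic orbits of cyclicity at most $L$ are not hyperbolic saddles. In particular, only finitely many are sinks, sources or elliptic.
\end{enumerate}
\end{theorem}

\begin{remark}
The law of $g_a$ has compact support and does not depend on $f_0$. Thus the conclusion is prevalent in the sense of \cite{HSY}, with composition in place of addition. Given a continuous family $(f^t)_{t\in\mathbb R^k}$ in $\mathcal G$, such as the standard family, Fubini's theorem shows that for almost every $a$ the conclusion holds for $g_a\circ f^t$ at Lebesgue almost every $t$. Probability cannot be replaced by Baire category, since the sinks of \cite{N1} have bounded cyclicity.
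\end{remark}

\begin{remark}
The closest earlier result is that of Gorodetski and Kaloshin \cite{GK}. They consider sinks localized near a saddle point and an orbit of homoclinic tangency. For bounded cyclicity there are then only polynomially many itineraries of each period, and the hyperbolic set is too small to be wild. The papers \cite{TY,BD,DS} allow horseshoes but only one passage. Theorem \ref{main} makes no assumption on the thickness, the dimension, the Jacobian or the order of the tangencies.

In other respects those results say more. The paper \cite{GK} also covers sinks whose cyclicity grows slowly with the period, and \cite{TY,BD,DS} concern given one-parameter families. As in \cite{GK,KH}, we apply the Borel--Cantelli lemma over the period, and (P2) is a version of the interpolation used there.
\end{remark}

\begin{remark}
We do not prove the conjectures of Palis and Carleson. The theorem shows that, almost surely, an infinite sequence of sinks or elliptic orbits must have cyclicity tending to infinity relative to every horseshoe. It makes no claim about each individual family; compare the dense set of families with persistent sinks in \cite{MT}.
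\end{remark}

\section{A coding of the periodic orbits}

\subsection{Notation}\label{notation}
Fix $f_0$, a parameter $a_*$, and a horseshoe $\Lambda$ of $f_{a_*}$. Tangent vectors are measured in a norm adapted to $\Lambda$. The letters $c,C$ denote positive constants independent of the period and of $a$.

Partition $\Lambda$ into finitely many relatively open compact sets, of diameter much smaller than an expansivity constant. Let $U$ be the union of small disjoint compact neighbourhoods $U_b$ of these sets, and let $\Omega'$ be a small compact neighbourhood of $a_*$. The \emph{itinerary} of an orbit $(z_t)$ is given by $w_t=b$ if $z_t\in U_b$, and $w_t=*$ if $z_t\notin U$. Standard hyperbolic theory gives the following for $a,a'\in\Omega'$.
\begin{itemize}
\item[(H1)] There are narrow stable and unstable cone fields on $U$. Along any orbit segment in $U$ one can choose invariant lines $E^u_t,E^s_t$ in these cones. They make an angle at least $c$, and the numbers
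$$u_t=\log\|Df_a|E^u_t\|,\qquad \sigma_t=-\log\|Df_a|E^s_t\|$$
lie in $[c,C]$. A periodic orbit contained in $U$ is a $c$-saddle.
\item[(H2)] There is $N_0$ such that, if $z_t\in U$ for $|t|\le N_0$, then the ball $B(z_0,c)$ lies in a single $U_b$.
\item[(H3)] For every $\varepsilon>0$ there is $N_\varepsilon$ with the following property. If $f_a,f_{a'}$ are $1/N_\varepsilon$-close in $C^0$, and their orbits $(z_t),(z'_t)$ lie in $U$ and have the same itinerary for $|t|\le N_\varepsilon$, then $\dist(z_0,z_0')<\varepsilon$.
\end{itemize}

If $\mathbf b$ is the itinerary of a segment $z_p,\dots,z_q$ in $U$, put
$$h(\mathbf b)=\inf\,\min\Big\{\sum_{p\le t<q}u_t,\ \sum_{p\le t<q}\sigma_t\Big\}.$$
The infimum is over all $a\in\Omega'$, all segments with this itinerary, and all choices of lines in (H1).

\begin{lemma}\label{words}
If the cones, $U$ and $\Omega'$ are small enough, there is $0<d<1$ such that $\#\{\mathbf b:h(\mathbf b)\le x\}\le Ce^{dx}$ for all $x\ge0$.
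\end{lemma}

\begin{proof}
Let $u$ be the logarithmic unstable derivative of $f_{a_*}$ on $\Lambda$. As $\Lambda$ is totally disconnected, none of its basic sets is an attractor. So the pressure of $-u$ is negative \cite[Theorem 4.11]{Bo}, and so is that of $-d_0u$ for some $0<d_0<1$. Thus $\sum_{\mathbf b}e^{-d_0u_*(\mathbf b)}<\infty$, where $u_*(\mathbf b)$ is the least Birkhoff sum of $u$ on the cylinder $\mathbf b$ of $\Lambda$.

Fix $d\in(d_0,1)$. Every segment in $U$ is closely shadowed by a segment of $\Lambda$ with the same itinerary. Hence $\sum u_t\ge(d_0/d)u_*(\mathbf b)$, provided the cones, $U$ and $\Omega'$ are small. The same argument applies to $\sigma$, using the inverse map. Therefore $\sum_{\mathbf b}e^{-dh(\mathbf b)}<\infty$.
\end{proof}

\subsection{The complexity of an itinerary}
Fix $L$. From now on $w=(w_t)_{t\in\mathbb Z/n}$ is the itinerary of a point of period $n$ and cyclicity at most $L$, for some $a\in\Omega'$. We describe $w$ by copying, as in the macro schemes of Storer and Szymanski \cite{SS}.

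\begin{definition}
A \emph{description} of $w$ is a partition of $\mathbb Z/n$ into at most $n^{19/20}$ intervals, each of which is \emph{given} or \emph{copied}, subject to the following rules.
\begin{itemize}
\item A given interval $I$ either contains no $*$ and costs $h(w|_I)$, or consists of one $*$ and costs nothing.
\item A copied interval costs nothing. It carries a shift $l$ such that $w_t=w_{t+l}$ for all its times $t$, and we draw arrows $t\to t+l$.
\item Following the arrows from any time leads to a given interval.
\end{itemize}
The \emph{complexity} $K(w)$ is the least total cost of a description.
\end{definition}

For large $n$ there is a description without copied intervals, so $0\le K(w)\le Cn$.

\begin{lemma}\label{kraft}
We have $\sum_we^{-dK(w)}\le e^{o(n)}$.
\end{lemma}

\begin{proof}
There are $e^{o(n)}$ choices of the intervals, their types and their shifts. Together with the words on the given intervals, these determine $w$. By Lemma \ref{words}, the sum of $e^{-dh}$ over the words on one given interval is at most $Cn$. Finally, $(Cn)^{n^{19/20}}=e^{o(n)}$.
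\end{proof}

\subsection{Reducing Theorem \ref{main} to three assertions}
Let $z_t=f_a^tz_0$ have period $n$. For a finite set $T$ of indices and $\alpha\in\mathbb R^T$, write $X_\alpha=\sum_{i\in T}\alpha_iX_i$. Let $Z(T,R)$ be the set of $\alpha\in[-1,1]^T$ for which there are vectors $\xi_t\in T_{z_t}M$, $0\le t\le n$, with
\begin{equation}\label{Z}
\xi_t=Df_a\,\xi_{t-1}+X_\alpha(z_t),\qquad|\xi_t|\le1,\qquad|\xi_n-\xi_0|\le e^{-Rn}.
\end{equation}
To first order, these are the changes of parameter that the orbit survives. We write $|Z(T,R)|$ for the volume of this set.

The theorem follows from three assertions.
\begin{itemize}
\item[(A)] If $T$ has bounded cardinality, the probability that some orbit with itinerary $w$ has $|Z(T,R)|\le V$ is at most $e^{o(n)}V$.
\item[(B)] An orbit which is not a $\gamma$-saddle has $|Z(T,R)|\le e^{-dK(w)-\gamma n}$ for one of $e^{o(n)}$ sets $T$ of bounded cardinality.
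\item[(C)] Almost surely there are finitely many periodic points of each period.
\end{itemize}
Their precise forms are Propositions \ref{propA}, \ref{propB} and \ref{propC}.

\begin{proof}[Proof of Theorem \ref{main}]
By (A), (B) and Lemma \ref{kraft}, the probability that $a\in\Omega'$ and $f_a$ has an orbit of period $n$ and cyclicity at most $L$ which is not a $\gamma$-saddle is at most
$$e^{o(n)}\sum_we^{-dK(w)-\gamma n}\le e^{-\gamma n+o(n)}.$$
By the Borel--Cantelli lemma, (1) holds relative to $U$, for all $L$ and almost all $a\in\Omega'$.

Every horseshoe has an isolating neighbourhood $U_0$ which is a finite union of closed balls from a fixed countable base. Fix such a $U_0$. For each $a_*$ at which $U_0$ isolates a horseshoe, choose $U$ and $\Omega'$ as above. Shrink $\Omega'$ so that, for $a\in\Omega'$, all sufficiently long segments in $U_0$ have their midpoints in $U$. Then (1) holds relative to $U_0$ almost everywhere in $\Omega'$. Countably many sets $\Omega'$ cover all these $a_*$, and there are countably many $U_0$. This proves (1), and (2) follows from (1) and (C).
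\end{proof}

\section{Proofs}

\subsection{From the linearized equation to probabilities}

\begin{proposition}\label{propA}
Let $N\ge1$ and $\eta>0$. For all large $n$, all $w$, all $T$ with $1\le\#T\le N$, and all $V\in[e^{-Nn},1]$, the following event has probability at most $e^{\eta n}V$: $a\in\Omega'$, and $f_a$ has a point of period $n$ with itinerary $w$ and $|Z(T,N)|\le V$.
\end{proposition}

We use three results of Yomdin and Gromov. Let $\|\cdot\|_r$ be the supremum of the derivatives of orders $1,\dots,r$. Below, $C$ may depend on $D$ and $r$.
\begin{itemize}
\item[(Y1)] If $G:[0,1]^D\to\mathbb R^2$ has $\|G\|_r\le Q$, where $Q\ge1$, then $\{|G|\le1\}$ is covered by the images of at most $CQ^{D/r}$ self-maps $\phi$ of $[0,1]^D$ with $\|\phi\|_r\le1$ and $\|G\circ\phi\|_r\le1$. See \cite{Y2,Gr}.
\item[(Y2)] Let $F$ be a smooth self-map of a closed $D$-manifold, with Lipschitz constant at most $C_0$, where $C_0\ge1$. Given $r$ and $\eta>0$, there are $\varepsilon,C>0$, depending on $F$ only through a $C^r$ bound, with the following property. Every $(n,\varepsilon)$ Bowen ball is covered by the images of at most $Ce^{\eta n}C_0^{Dn/r}$ maps $\psi$ on $[0,1]^D$ with $\|F^t\circ\psi\|_r\le1$ for $0\le t\le n$. See \cite{Y2,Gr,Bu}.
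\item[(Y3)] Let $\varphi:[0,1]^D\to\mathbb R^m$ have $\|\varphi\|_r\le1$, with $m\le D$. Let $s_1\ge\dots\ge s_m>0$ and $0<\varepsilon\le1$. The values of $\varphi$ at points where the singular values of $D\varphi$ are at most $s_1,\dots,s_m$ can be covered by at most $C\sum_{l=0}^ms_1\cdots s_l\,\varepsilon^{-l-(D-l)/r}$ balls of radius $\varepsilon$. See \cite{Y1} and \cite[Chapter 9]{YC}.
\end{itemize}
Take $\varepsilon=V$ in (Y3) and sum over dyadic values of the $s_l$ between $V$ and $C$. It follows that the values of $\varphi$ at points where the product of the singular values is at most $CV$ have measure at most
\begin{equation}\label{sard}
C(1+|\log V|)^m\,V^{1-D/r}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{propA}]
Fix the coordinates of $a$ outside $T$, and put $m=\#T$ and $D=m+2$. Extend the family smoothly from $[-1,1]^T$ to a torus, and let $F(z,a_T)=(f_az,a_T)$. The $C^r$ norms of $F$ are bounded in terms of $r$ and $N$. Let $\mathcal B$ be the set of pairs $(z,a_T)$ as in the statement. Choose $r$ large, and take $\varepsilon$ from (Y2) with $\eta/2$ in place of $\eta$.

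Only boundedly many times are within $N_\varepsilon$ of a symbol $*$. By (H3), the set $\mathcal B$ is therefore covered by a bounded number of Bowen balls. Apply (Y2) to each. Subdivide the resulting maps $\psi$ into boundedly many pieces and discard those that miss $\mathcal B$. The $M$-components of $\psi$ and $F^n\circ\psi$ then lie in a common chart. Let $G$ be their difference, and apply (Y1) to $e^{Nn}G$. We obtain at most
$$Ce^{\eta n/2}(C_0e^N)^{Dn/r}$$
maps, again denoted by $\psi$, which cover $\mathcal B$ and satisfy $\|F^t\circ\psi\|_r\le C$ and $\|DG\|\le e^{-Nn}$.

Let $\varphi$ be the parameter component of $\psi$, and suppose that $\psi(y)\in\mathcal B$. For a vector $e$ with $|e|\le c$, the vectors $D(F^t\circ\psi)(y)e=(\xi_t,\alpha)$ satisfy \eqref{Z}. So $D\varphi(y)$ maps a ball of radius $c$ into $Z(T,N)$, and the product of its singular values is at most $CV$.

Now apply \eqref{sard} to each $\varphi$. Since $V\ge e^{-Nn}$, the projection of $\mathcal B$ to the parameters has measure at most $e^{\eta n}V$, if first $r$ and then $n$ is large. Integrate over the remaining coordinates.
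\end{proof}

\subsection{Constraints along an orbit that is not a saddle}

\begin{proposition}\label{propB}
There is $\gamma>0$ such that the following holds for every sufficiently large $N$. Let $a\in\Omega'$, and let $z_0$ have period $n\ge N$, cyclicity at most $L$ and itinerary $w$. If its orbit is not a $\gamma$-saddle, there is $T\subset\mathcal I_n\cup\mathcal J_1\cup\dots\cup\mathcal J_N$ with $1\le\#T\le N$ and
$$|Z(T,N)|\le e^{-dK(w)-\gamma n}.$$
\end{proposition}

The statement becomes weaker as $N$ increases or $\gamma$ decreases. We argue by contradiction, and fix a sequence of counterexamples with $\gamma\to0$ and $N\to\infty$. We need four lemmas about this sequence. Throughout the subsection, limits and the notation $o(\cdot)$ refer to a fixed nonprincipal ultrafilter, and assertions about the orbits hold for a set of indices in the ultrafilter.

The \emph{size} of a sequence $x$ of numbers or vectors is
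$$\sz x=\lim\tfrac1n\log|x|.$$
Real sequences of size less than $+\infty$, modulo those of size $-\infty$, form a field $\mathbb K$, the asymptotic field of Robinson \cite{LR}. We have $\sz{xy}=\sz x+\sz y$ and $\sz{x+y}\le\max(\sz x,\sz y)$, with equality if $\sz x\ne\sz y$. A square matrix is \emph{unimodular} if its entries have size at most $0$ and its determinant has size $0$. Its inverse is then unimodular, and so is its sum with any matrix whose entries have negative size.

\subsubsection*{The linearized equation}
By (H1), the orbits leave $U$. Cut $\mathbb Z/n$ into at most $2L$ \emph{pieces}: the maximal intervals of times spent in $U$, and the single times spent outside $U$. On the former choose $E^u_t,E^s_t$ as in (H1). On the latter choose any orthogonal splitting. Let $\Pi^u,\Pi^s$ be the associated projections, and put $A_{p,t}=Df_a^{t-p}(z_p)$. The first time of a piece is called a \emph{junction}.

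Following Shilnikov \cite{Sh}, we prescribe stable data at the start of a piece and unstable data at its end. A \emph{column} $x$ consists of vectors $x_S^s\in E_p^s$ and $x_S^u\in E_q^u$ for each piece $S=[p,q]$. A \emph{row} $\lambda$ consists of a covector $\lambda_p$ at $z_p$ for each junction $p$. Put
\begin{align*}
J(\lambda,x)&=\sum_{S=[p,q]}\big(\lambda_px_S^s-\lambda_{q+1}A_{q,q+1}x_S^u+J_S(\lambda,x)\big),\\
J_S(\lambda,x)&=\lambda_pA_{p,q}^{-1}x_S^u-\lambda_{q+1}A_{p,q+1}x_S^s.
\end{align*}
A row defines covectors $v_t$ along the orbit. At a junction, $v_p=\lambda_p$. For $p<t\le q$,
$$v_t=v_t^++v_t^-,\qquad v_t^+=\lambda_pA_{p,t}^{-1}\Pi^u,\qquad v_t^-=\lambda_{q+1}A_{t,q+1}\Pi^s.$$
For any $n$-periodic sequence $\xi_t$, telescoping on each piece gives
$$\sum_tv_t(\xi_t-A_{t-1,t}\xi_{t-1})=J(\lambda,x),\qquad\text{where } x_S^s=\Pi^s\xi_p,\ x_S^u=\Pi^u\xi_q.$$
Write $\lambda[X]=\sum_tv_t(X(z_t))$. Then \eqref{Z} implies
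\begin{equation}\label{dual}
|\lambda[X_\alpha]|\le C\|J(\lambda,\cdot)\|+C|\lambda|e^{-Rn}\qquad\text{for }\alpha\in Z(T,R).
\end{equation}
Using orthonormal coordinates, we regard rows and columns as vectors over $\mathbb K$. A \emph{test row} is a row with $\sz{J(\lambda,\cdot)}\le0$.

Rescale time by $1/n$. In the limit the \emph{long} pieces, those of positive length, tile the circle $\mathbb R/\mathbb Z$. For an interval $I$ in a long piece, let $u(I)$ and $\sigma(I)$ be the limits of $\frac1n\sum u_t$ and $\frac1n\sum\sigma_t$ over $I$. Both are comparable to the length of $I$.

On a long piece $S=[p,q]$ define the \emph{amplitudes} at $\theta=\lim t/n$ by
$$\lambda^\pm(\theta)=\sz{v_t^\pm},\qquad x^+(\theta)=\sz{A_{p,t}x_S^s},\qquad x^-(\theta)=\sz{A_{t,q}^{-1}x_S^u}.$$
As $\theta$ increases, $\lambda^+$ decreases and $x^-$ increases at the rate $u$, while $\lambda^-$ increases and $x^+$ decreases at the rate $\sigma$. The two terms of $J_S(\lambda,x)$ have sizes
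\begin{equation}\label{coupling}
\lambda^+(\theta)+x^-(\theta)\quad\text{and}\quad\lambda^-(\theta)+x^+(\theta),
\end{equation}
whatever the choice of $\theta$.

The first lemma says that test rows are large along the whole orbit, in a triangular pattern.

\begin{lemma}\label{peel}
There are numbers $0=\tau_0\le\tau_1\le\dots\le\tau_m$ and, for each step $j=1,\dots,m$, finitely many test rows. Each of these rows $\lambda$ has two closed intervals $I_\lambda^+,I_\lambda^-$, one of which may be empty. The nonempty intervals have positive length, each lies in a long piece, and together they tile the circle. For a row $\lambda$ of step $j$:
\begin{itemize}
\item[(a)] $\lambda^\pm\le\tau_j$ on every interval of step at least $j$ other than $I_\lambda^\pm$;
\item[(b)] $\lambda^+=\tau_j$ at the right end of $I_\lambda^+$, and $\lambda^-=\tau_j$ at the left end of $I_\lambda^-$, whenever the interval is nonempty;
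\item[(c)] if both intervals are nonempty, then $\min\{u(I_\lambda^-),\sigma(I_\lambda^+)\}=\tau_j-\tau_{j-1}$.
\end{itemize}
Moreover:
\begin{itemize}
\item[(d)] there is a row $\lambda$ with $\sz\lambda=0$ and $\sz{J(\lambda,\cdot)}<0$, supported on junctions within $o(n)$ of one another.
\end{itemize}
\end{lemma}

\begin{proof}
We perform a Gaussian elimination, during which intervals are removed from the long pieces. What remains of a long piece is either empty or an open interval, called a \emph{gap}. The gaps separate the junctions into \emph{clusters}.

Attach to the junction $p$ the row coordinates $\lambda_p$, the coordinate $x^s$ of the piece starting at $p$, and the coordinate $x^u$ of the piece ending at $p-1$. Write $J=J'+J''$, where $J''$ is the sum of $J_S$ over the pieces that contain a gap. Then $J'$ is block diagonal, with one square block for each cluster.

\smallskip
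\emph{States.} A state consists of the gaps, a number $\tau$, and a basis of the rows and of the columns of each cluster. Each basis element is \emph{free} or \emph{frozen}, and each cluster has as many frozen rows as frozen columns. We require:
\begin{itemize}
\item[(i)] on the gaps, basis rows have amplitudes at most $\tau$, and basis columns have amplitudes at most $-\tau$;
\item[(ii)] the entries of $J'$ have size at most $0$, and its frozen block is unimodular;
\item[(iii)] every coordinate column is a combination of free columns with coefficients of size at most $0$, plus some combination of frozen columns.
\end{itemize}
Inside a gap the inequalities in (i) are strict. By \eqref{coupling}, all entries of $J''$ therefore have negative size. We start with $\tau=0$, nothing removed, and the coordinate bases, all free.

To \emph{normalize} a state, subtract frozen rows from free rows, and frozen columns from free columns, within each cluster, so that the free--frozen entries of $J'$ vanish. By (ii) the coefficients have size at most $0$. If some free--free entry now has size $0$, freeze its row and its column, and repeat. This preserves (i)--(iii). At the end, all free--free entries have negative size.

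\smallskip
\emph{If there is a gap, there is a free row.} Suppose not, and let $S=[p,q]$ contain a gap. Then $J-J_S$ is unimodular in our bases. Let $t/n$ tend to the midpoint of the gap. There the basis rows have amplitudes at most $\tau-2\varepsilon$, for some $\varepsilon>0$.

Take a solution $\xi_l=A_{t,l}\xi_t$, $t\le l\le t+n$. Let $x$ be the column of its boundary data, with $x_S^u=\Pi^u\xi_q$ and $x_S^s=\Pi^s\xi_{p+n}$. The equations at the junctions say that
$$(J-J_S)(\lambda,x)=v_t^-\xi_t-v_t^+\xi_{t+n}\qquad\text{for every row }\lambda.$$
Put $\mu=\max(\sz{\Pi^s\xi_t},\sz{\Pi^u\xi_{t+n}})$. By unimodularity, the coordinates of $x$ in the column basis have size at most $\mu+\tau-2\varepsilon$. By (i), the amplitudes of $x$ at the midpoint are at most $\mu-2\varepsilon$. These amplitudes are $\sz{\Pi^u\xi_t}$ and $\sz{\Pi^s\xi_{t+n}}$. The sequence of solutions was arbitrary, so all solutions satisfy
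$$\max\big(|\Pi^u\xi_t|,|\Pi^s\xi_{t+n}|\big)\le e^{-\varepsilon n}\max\big(|\Pi^s\xi_t|,|\Pi^u\xi_{t+n}|\big).$$
Thus $A_{t,t+n}$ preserves the cone $|\Pi^s\xi|\le|\Pi^u\xi|$, and on it multiplies $|\Pi^u\xi|$ by at least $e^{\varepsilon n}$. The inverse acts likewise on the complementary cone. So the orbits are $\varepsilon$-saddles, contrary to $\gamma\to0$.

In particular, the normalized initial state has a free row. The changes of basis made so far are unimodular, so this row satisfies (d).

\smallskip
\emph{Moves.} Consider a normalized state with at least one gap. A cluster $P$ is \emph{live} if it has free rows. On the gaps, a row of $P$ has only two amplitudes that can be finite: $\lambda^+$ on the gap after $P$, and $\lambda^-$ on the gap before $P$. Each is largest at the end adjacent to $P$. A side of $P$ is \emph{active} if some free row attains $\tau$ at that end.

Choose $\lambda_P$, either a free row or the sum of two, which attains $\tau$ on all active sides. We then make one of the following moves.

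\begin{itemize}
\item[1.] Suppose that some live cluster $P$ has an inactive side. Keep $\tau$, and multiply the free rows of $P$ by $e^{yn}$. If $P$ has an active side, remove there the interval on which the amplitude of $\lambda_P$ is now at least $\tau$.
\item[2.] Suppose that both sides of every live cluster are active. Replace $\tau$ by $\tau+\Delta$. Multiply all frozen rows by $e^{\Delta n}$ and all frozen columns by $e^{-\Delta n}$. For each live $P$, remove an initial interval $I^+$ of the next gap and a final interval $I^-$ of the preceding gap, determined by
$$u(I^+)=\sigma(I^-)=:y_P,\qquad\min\{u(I^-),\sigma(I^+)\}=\Delta.$$
Multiply the free rows of $P$ by $e^{(\Delta+y_P)n}$.
\end{itemize}
We increase $y$, or $\Delta$, from $0$ until the first of these events: a gap closes; a free--free entry of $J'$ reaches size $0$; an inactive side becomes active.

One of the events does occur. Otherwise the move is of the first kind, and a free row $\lambda$ of $P$ has $J'(\lambda,\cdot)=0$ and $\lambda^+=-\infty$ on the next gap. At the last junction $p$ of $P$, the second fact gives $\lambda_p|E^u=0$, and the first gives $\lambda_p|E^s=0$. If $P$ has an earlier junction, the two columns of the preceding piece show that $\lambda$ vanishes at the preceding junction too. Continuing in this way gives $\lambda=0$, which is absurd.

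Both moves preserve (i). For the free columns in the second move, this holds because their amplitudes drop by $\sigma(I^+)\ge\Delta$ and $u(I^-)\ge\Delta$ across the removed intervals. Condition (iii) is unaffected.

For (ii), only the closing of a gap needs comment. The corresponding term $J_S$ then passes from $J''$ to $J'$. Its entries have size at most $0$, by continuity in the parameter of the move. Its frozen--frozen entries were not changed by the move, so they still have negative size. Hence (ii) is preserved.

After each move we normalize again. Gaps close and rows freeze only finitely often. Between such events, every move activates a side and deactivates none. So after finitely many moves no gap is left.

\smallskip
\emph{The test rows.} Let $\tau_j$ be the value of $\tau$ after the $j$th move, and use the bases at the end of that move, before normalization. All entries of $J$ have size at most $0$, and its frozen block is unimodular.

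Let $P$ be a cluster next to which something was removed. Subtract from the rescaled $\lambda_P$ a combination of frozen rows, with coefficients of size at most $0$, so that the result $\lambda$ pairs to zero under $J$ with every frozen column. By (iii), $\lambda$ is a test row. Let $I_\lambda^\pm$ be the closures of the intervals removed next to $P$.

Properties (a)--(c) hold for $\lambda_P$ by construction. The frozen rows have amplitudes at most $\tau_j$ on the gaps as they were before the move. So (a)--(c) also hold for $\lambda$.
\end{proof}

Part (d) already gives one exponentially strong constraint. This will suffice when $K(w)=o(n)$.

\begin{lemma}\label{one}
There are $k\in\mathbb N$, $i\in\mathcal J_k$ and $\varepsilon>0$ such that $|Z(\{i\},1)|\le e^{-\varepsilon n}$.
\end{lemma}

\begin{proof}
Take $\lambda$ from Lemma \ref{peel}(d), and a junction $p$ with $\sz{\lambda_p}=0$. One of $z_{p-1},z_p$ lies outside $U$. By (H2), for a large fixed $k$ there are at most $k$ times $t$ with $\dist(z_t,z_p)\le1/k$, and each is within a bounded distance of a junction. Consider such a time $t\ne p$.

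If the cyclic distance from $t$ to $p$ is not $o(n)$, then $\sz{v_t}<0$, because $v^\pm$ decay exponentially away from the support of $\lambda$.

If $t=p+l$ with $l=o(n)$, then $\sz{\dist(z_t,z_p)}=0$. Otherwise, since $f_a^{\pm l}$ have Lipschitz constants $e^{o(n)}$, all of $z_p,z_{p+l},\dots,z_{p+kl}$ would be exponentially close to $z_p$. This would give more than $k$ times.

Apply (P2) at $z_p$ with $v=\lambda_p$, making $X$ vanish at the points of the second kind. Then $\sz{\lambda[X]}=0$, so $\sz{\lambda[X_i]}\ge0$ for some $i\in\mathcal J_k$. For $R=1$ the right side of \eqref{dual} has negative size, and the lemma follows.
\end{proof}

\subsubsection*{Repetitions in the itinerary}
Represent the test rows of Lemma \ref{peel} by real rows. Partition the times $p<t\le q$ of each long piece into integer intervals $\hat I_\lambda^\pm$ that converge to the $I_\lambda^\pm$.

A time $t\in\hat I_\lambda^\pm$ inherits the step $j(t)$ of $\lambda$. Its \emph{priority} is $\pi(t)=\log|v_t^\pm|$, computed for the row $\lambda$, where $v_t^+$ is measured on $E_t^u$ and $v_t^-$ on $E_t^s$. Thus $\pi$ decreases on $\hat I^+_\lambda$ and increases on $\hat I^-_\lambda$, by between $c$ and $C$ per unit of time.

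Put $\ell_1=n^{1/10}$, $\ell_2=n^{1/5}$ and $\ell_3=n^{2/5}$. Let $\mathcal E$ consist of the times that lie in no $\hat I^\pm_\lambda$, or within $2\ell_3$ of an endpoint of one. Then $\#\mathcal E=o(n)$. Write $t\sim t'$ if $\dist(z_t,z_{t'})\le e^{-\sqrt n}$. By (H2),
\begin{equation}\label{agree}
t\notin\mathcal E,\ t\sim t'\quad\Longrightarrow\quad w_{t+l}=w_{t'+l}\ \text{ for }|l|\le\ell_3.
\end{equation}
For $t\notin\mathcal E$ we use the following terms.
\begin{itemize}
\item A time $t'$ \emph{precedes} $t$ if $t'\in\mathcal E$, or $j(t')<j(t)$, or $j(t')=j(t)$ and $\pi(t')\ge\pi(t)+\ell_2$.
\item The time $t$ is \emph{repeated} if some $t'$ preceding it satisfies $w_{t+l}=w_{t'+l}$ for $|l|\le\ell_1$.
\item The time $t$ is \emph{dominant} if every other $t'\sim t$ lies outside $\mathcal E$ and is preceded by $t$.
\item The time $t$ is \emph{exceptional} if it is neither repeated nor dominant.
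\end{itemize}

\begin{lemma}\label{ties}
After multiplying each test row by a suitable number in $[e^{-\sqrt n},1]$, there are only $o(n)$ exceptional times.
\end{lemma}

\begin{proof}
Such factors change no sizes. Choose their logarithms independently and uniformly in $[-\sqrt n,0]$.

Let $t$ be exceptional. By \eqref{agree}, no $t'\sim t$ precedes $t$. As $t$ is not dominant, there is $t'\sim t$ with $t'\ne t$, $t'\notin\mathcal E$, $j(t')=j(t)$ and $|\pi(t')-\pi(t)|<\ell_2$. There are three cases.

\emph{The time $t'$ belongs to another row $\lambda'$.} Then the largest priority of a time $t''\sim t$ belonging to $\lambda'$ is within $\ell_2$ of $\pi(t)$. For given $t$ and $\lambda'$, this has probability at most $2\ell_2/\sqrt n$. So the factors can be chosen such that this case occurs for $o(n)$ times $t$.

\emph{The time $t'$ lies in the same interval as $t$.} Then $|t'-t|\le\ell_2/c$. By \eqref{agree}, $w$ has period $|t'-t|$ on $[t-\ell_3,t+\ell_3]$. Shift $t$ in the direction of increasing $\pi$, by a multiple of this period lying between $\ell_2/c$ and $2\ell_2/c$. The resulting time shows that $t$ is repeated. So this case does not occur.

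\emph{The time $t'$ lies in the other interval of the same row.} Then $\pi$ has opposite monotonicity near $t$ and near $t'$. Let $\ell_2/c\le|l|\le\ell_3/2$, with the sign for which $\pi(t+l)<\pi(t)$. Then
$$\pi(t'+l)-\pi(t+l)\ge2c|l|-\ell_2\ge\ell_2.$$
By \eqref{agree}, the time $t+l$ is repeated or lies in $\mathcal E$. So two exceptional times of this kind in one interval are at distance less than $\ell_2/c$ or more than $\ell_3/2$. Their number is $O(n\ell_2/\ell_3)=o(n)$.
\end{proof}

\begin{lemma}\label{many}
If $K(w)$ is not $o(n)$, there are a constant $R$ and a nonempty set $T\subset\mathcal I_n$ of bounded cardinality such that $|Z(T,R)|\le e^{-K(w)+o(n)}$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a test row of step $j$. If its intervals contain dominant times, let $t_\lambda$ be one of highest priority, and put
$$y_\lambda=\lim\pi(t_\lambda)/n-\tau_j\ge0.$$
Otherwise put $y_\lambda=0$. Let $\mathcal R_j$ be the set of rows of step $j$ with $y_\lambda>0$, and define
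$$\Gamma=\sum_{j=1}^m\sum_{\lambda\in\mathcal R_j}(y_\lambda+\tau_j-\tau_{j-1}).$$
We prove that $K(w)\le\Gamma n+o(n)$ and that $|Z(T,R)|\le e^{-\Gamma n+o(n)}$.

\smallskip
\emph{The complexity.} The dominant times of $\lambda$ lie in the subintervals of $\hat I^+_\lambda$ and $\hat I^-_\lambda$ on which $\pi\le\pi(t_\lambda)$. By Lemma \ref{peel}(b), the sum of $u_t$ over the first and the sum of $\sigma_t$ over the second are each at most $y_\lambda n+o(n)$. This bounds the cost of each. If both are present, then by (c) one of them also costs at most $(\tau_j-\tau_{j-1})n+o(n)$. So all these subintervals together cost at most $\Gamma n+o(n)$.

Let $\mathcal E'$ be the $\ell_1$-neighbourhood of $\mathcal E$. Declare given the components of $\mathcal E'$, split at the symbols $*$, and the parts of the above subintervals outside $\mathcal E'$. Cut the remaining times into $O(n/\ell_1)$ blocks of length at most $\ell_1$.

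If a block contains a repeated time $t$, copy it with the corresponding shift $t'-t$. Otherwise all its times are exceptional, and we declare it given. By Lemma \ref{ties}, these given blocks and $\mathcal E'$ cost $o(n)$.

If $t'\in\mathcal E$, the arrows from the block end in $\mathcal E'$. Otherwise they end in the interval containing $t'$. Each arrow then either lowers the step, or keeps the step and raises the priority by at least $\ell_2-2C\ell_1>0$. So the arrows have no cycles, and we have a description of cost at most $\Gamma n+o(n)$. In particular $\Gamma>0$.

\smallskip
\emph{The volume.} For $\lambda\in\mathcal R_j$, choose $i(\lambda)\in\mathcal I_n$ by (P1), at the point $z_{t_\lambda}$ and for the covector $v^\pm_{t_\lambda}$ that defines $\pi(t_\lambda)$. Put
$$\rho_\lambda=\delta_ne^{\pi(t_\lambda)},\qquad\text{so that}\quad\sz{\rho_\lambda}=\tau_j+y_\lambda.$$
For any row $\lambda'$, only times $t\sim t_\lambda$ contribute to $\lambda'[X_{i(\lambda)}]$. By dominance, they all have step at least $j$. Lemma \ref{peel}(a) therefore gives
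\begin{equation}\label{old}
\sz{\lambda'[X_{i(\lambda)}]}\le\tau_{j-1}\qquad\text{if $\lambda'$ has step less than $j$.}
\end{equation}

Now let $\lambda'$ have step $j$. Its covectors $v_t^\pm$ at times $t\sim t_\lambda$ have size at most $\tau_j$, unless $t\in\hat I^\pm_{\lambda'}$. In the latter case, if $t\ne t_\lambda$, dominance bounds their norms by $Ce^{\pi(t_\lambda)-\ell_2}$. Since $y_\lambda>0$ and $ne^{-\ell_2}\to0$, we get
$$|\lambda[X_{i(\lambda)}]|\ge c\rho_\lambda,\qquad\lambda'[X_{i(\lambda)}]=o(\rho_\lambda)\quad(\lambda'\in\mathcal R_j,\ \lambda'\ne\lambda).$$
So the indices $i(\lambda)$, $\lambda\in\mathcal R_j$, are distinct. Let $T_j$ be the set they form. For $\alpha$ supported on $T_j$,
\begin{equation}\label{new}
\max_{\lambda\in\mathcal R_j}|\lambda[X_\alpha]|\ge c\max_{\lambda\in\mathcal R_j}\rho_\lambda|\alpha_{i(\lambda)}|.
\end{equation}

Let $T=\bigcup T_j$, and let $R$ exceed the sizes of all the test rows. By \eqref{dual}, there is $Q$ with $1\le Q\le e^{o(n)}$ such that $Z(T,R)\subset Z_m$, where
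$$Z_j=\big\{\alpha\in[-1,1]^T:\ |\lambda[X_\alpha]|\le Q\ \text{ for }\lambda\in\mathcal R_1\cup\dots\cup\mathcal R_j\big\}.$$
These sets are convex and symmetric. By \eqref{old}, $Z_{j-1}$ contains a cube centred at $0$ in the subspace $\mathbb R^{T_j}$, of side $e^{-\tau_{j-1}n-o(n)}$.

In this cube take a grid with spacing $3Q/(c\rho_\lambda)$ in the coordinate $i(\lambda)$. By \eqref{new}, the translates of $Z_j$ by the grid points are disjoint. They lie in $2Z_{j-1}$. Counting the grid points gives
$$|Z_j|\le|Z_{j-1}|\exp\Big(-n\sum_{\lambda\in\mathcal R_j}(y_\lambda+\tau_j-\tau_{j-1})+o(n)\Big).$$
Multiplying over $j$ yields $|Z(T,R)|\le e^{-\Gamma n+o(n)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propB}]
Let $\kappa=\lim K(w)/n$ along the sequence of counterexamples. If $\kappa=0$, Lemma \ref{one} gives
$$|Z(\{i\},1)|\le e^{-dK(w)-\varepsilon n/2}.$$
If $\kappa>0$, Lemma \ref{many} and $d<1$ give
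$$|Z(T,R)|\le e^{-dK(w)-(1-d)\kappa n/2}.$$
The set $Z(T,R)$ decreases as $R$ increases. Since $\gamma\to0$ and $N\to\infty$, either bound contradicts the choice of the sequence.
\end{proof}

\subsection{Orbits of bounded period}

\begin{proposition}\label{propC}
For almost every $a$, each iterate of $f_a$ has finitely many fixed points.
\end{proposition}

\begin{proof}
This is the usual transversality argument. Let $z$ have least period $n$ for $f_a$. Take $k$ so large that no other point of the orbit is within $1/k$ of $z$. Let $T\subset\mathcal J_k$ index the perturbations built on one bump that equals $1$ near $\chi_az$.

Combinations of the $X_i$, $i\in T$, realize every $1$-jet at $z$ of a vector field, or of a divergence-free field in the conservative case. So the map sending $a_T$ to the $1$-jet of $f_a^n$ at $z$ is a submersion into the space of $1$-jets, area-preserving in the conservative case. This remains true near $(z,a)$.

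The jets that fix their base point and have a given root of unity as an eigenvalue form a finite union of submanifolds of codimension at least $3$. With the other coordinates of $a$ fixed, the corresponding pairs $(z,a_T)$ thus form a set of dimension less than $\#T$. It projects to a null set of parameters.

Countably many such neighbourhoods suffice. So almost surely no multiplier of a periodic orbit is a root of unity. Every fixed point of every iterate is then isolated, and $M$ is compact.
\end{proof}

\end{document}
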